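\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\YY}{{\mathcal Y}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Strange duality on K3 and Enriques surfaces]{On strange duality for Enriques surfaces\\ and for K3 surfaces at all levels}
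\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $A$ be a line bundle on a smooth projective surface $S$, with $h^0(A)=a+b$ and no higher cohomology. The pairs of subschemes of lengths $a$ and $b$ lying on a common curve of $|A|$ define a divisor in $S^{[a]}\times S^{[b]}$. Its equation is a tensor in
$$
{\textstyle\bigwedge^a}H^0(A)\otimes{\textstyle\bigwedge^b}H^0(A),
$$
and this tensor is nondegenerate (see \cite{MO2}). In terms of ideal sheaves, the divisor is given by $H^0(I\otimes I'\otimes A)\neq0$. This description makes sense in any rank. If $M$ and $N$ are moduli spaces of sheaves $E$ and $F$ with $\chi(E\otimes F)=0$ and $H^2(E\otimes F)=0$, then the condition $H^0(E\otimes F)\ne 0$ is the vanishing of a section $\theta$ of a line bundle $L\boxtimes L'$ on $M\times N$, at least when $H^1(\OO_S)=0$. One obtains a map
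\begin{equation}\label{eqD}
D:H^0(N,L')^*\longrightarrow H^0(M,L).
\end{equation}
Le Potier's strange duality problem asks when $D$ is an isomorphism.

For curves, the corresponding statement holds in all ranks and at all levels, by Belkale \cite{Be2} and Marian and Oprea \cite{MO1}. For K3 surfaces, early cases are due to O'Grady \cite{OG}, among others. Marian and Oprea \cite{MO3,MO4} proved the duality on elliptic K3 surfaces for sheaves of fiber degree one, and on a generic polarized K3 surface $(S,H)$ when both first Chern classes equal $H$, under some numerical restrictions. Makarova \cite{Ma} treated other elliptic surfaces. These proofs reduce the question to the Hilbert schemes above, so they concern primitive Mukai vectors. Higher levels are out of their reach: replacing $L$ by $L^l$ multiplies the Mukai vector of $F$ by $l$, and $N$ becomes singular. For Enriques surfaces we know of no earlier general result in higher rank.

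We prove strange duality for Mukai vectors of arbitrary divisibility on every projective K3 surface, and for primitive Mukai vectors on every Enriques surface. Write $V=E^\vee$ and $W=F$, so that $\theta$ is the determinant of $\RHom(V,W)$ and the classes $v,w$ of $V,W$ are orthogonal for the Mukai pairing. If $v^2,w^2>0$, they span a positive plane. We call a generic Bridgeland stability condition {\it adapted} to $(v,w)$ if its central charge is close to the projection onto this plane. The precise definition is in the next section. Adapted stability conditions always exist, possibly after interchanging $v$ and $w$.

\begin{theorem}\label{main}
Let $S$ be a complex projective K3 or Enriques surface, and let $v,w$ be classes with $\langle v,w\rangle=0$ and $v^2,w^2>0$. If $S$ is an Enriques surface, assume that $v,w$ are primitive and $v^2,w^2\geq4$. Let $\sigma$ be adapted to $(v,w)$, and put $M=M_\sigma(v)$, $N=M_\sigma(w)$. Then $D$ is an isomorphism.
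\end{theorem}

The proof uses the subobjects $V_i$ of class $v$ of an object $X$ of class $v+w$. For $i\neq j$ the map $V_i\to X/V_j$ forces $\theta(V_i,X/V_j)=0$. This observation is used by Belkale \cite{Be1}, by Derksen, Schofield and Weyman \cite[\S7]{DSW} for quivers, in \cite{MO1} for curves, and by Bertram, Goller and Johnson \cite{BGJ} for del Pezzo surfaces. There one needs the $V_i$ to be finite in number, and one compares their number with $h^0(L)$. We need neither. The same observation computes Grothendieck's trace on the derived scheme of subobjects (Section~\ref{sectrace}), and this gives an interpolation formula for any section of $L$ in terms of theta functions. The quotients $X/V_j$ may be unstable. In Section~\ref{secsections} we show that they contribute no new theta functions, using Halpern-Leistner's quantization theorem.

In Section~\ref{secsheaves} we deduce the duality for Gieseker moduli spaces, under an explicit bound on the discriminants that does not depend on the levels. In Section~\ref{secapp} we obtain the Verlinde formula for the singular moduli spaces on K3 surfaces.

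\section{Basic Notation}\label{secnot}

From now on $S$ is a complex projective K3 or Enriques surface with canonical bundle $K$. The {\it class} of an object of $D^b(S)$ is its image in the Grothendieck group modulo differences of points. It records the rank, the determinant and the Euler characteristic. The classes modulo torsion form the Mukai lattice $\Lambda$. Its pairing $\langle a,b\rangle=-\chi(a,b)$ is symmetric of signature $(2,\rho(S))$. Primitivity and proportionality refer to $\Lambda$.

Let $\Stab^\dagger(S)$ be the distinguished component of the space of stability conditions $\sigma=(Z,\PP)$. We recall some facts from \cite{Br,MMS} and \cite[\S3]{NY}. We have $Z=\langle\Omega,\cdot\rangle$, where $\re\Omega$ and $\im\Omega$ span a positive plane with a fixed orientation. The map $\sigma\mapsto\Omega$ is a covering of the set of such $\Omega$, with the hyperplanes $a^\perp$ removed for certain classes with $a^2\in\{-1,-2\}$. Stable objects satisfy $a^2\geq-2$. Each $\PP(\phi)$ is preserved by $-\otimes K$.

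We say that $\sigma$ is {\it generic} for $v$ if it lies on no wall for $v$. Then all stable factors of semistable objects of class $v$ have classes proportional to $v$.

Let $v,w$ be as in Theorem~\ref{main}, ordered so that $v+iw$ has the above orientation. For $\kappa$ orthogonal to $v$ and $w$, put $|\kappa|=\sqrt{-\kappa^2}$. We call $\sigma\in\Stab^\dagger(S)$ {\it adapted} to $(v,w)$ if it is generic for $v$ and $w$ and if, up to the action of $\widetilde{\GL}{}^+_2({\mathbb R})$,
\begin{equation}\label{eqadapt}
Z(v)=1,\qquad Z(w)=i,\qquad |Z(\kappa)|<\epsilon|\kappa|\quad\text{for all }0\neq\kappa\perp v,w.
\end{equation}
Here $\epsilon>0$ is a small constant depending only on $\Lambda,v,w$. It is fixed in Lemma~\ref{lemnum} and Proposition~\ref{proppos}. We always normalize $\sigma$ by (\ref{eqadapt}). Moving $\sigma$ inside its chambers, we may also assume that $Z$ is rational.

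Let $\MM=\MM_\sigma(v)$ and $\NN=\MM_\sigma(w)$ be the derived stacks \cite{TV} of objects $V\in\PP(0)$ of class $v$ and $W\in\PP(\frac12)$ of class $w$. We use the same letters $V,W$ for the universal families. For families over a base, $\RHom$ means the relative complex on that base. The tangent complex of $\MM$ is $\RHom(V,V)[1]$, so $\MM$ is quasi-smooth of virtual dimension $v^2$. The classical truncations $\MM^\cl$ and $\NN^\cl$ have good moduli spaces $M$ and $N$ \cite{AHLH}.

For two families $E,F$ we put
$$
\lambda(E,F)=\det\RHom(E,F)^{-1}.
$$
This is additive in each argument. Suppose that $\RHom(E,F)$ has rank $0$ and amplitude $[0,1]$. Then it is locally a square matrix, and the determinant of this matrix is a section $\theta(E,F)$ of $\lambda(E,F)$. The section is pulled back from the smooth stack of all such complexes, so it is also defined over derived bases. Comparing phases and using Serre duality, we get
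\begin{equation}\label{eqamp}
\RHom(E,F)\text{ has amplitude }[0,1]\quad\text{for }E\in\PP(0),\ F\in\PP(0,1).
\end{equation}
Here and below $\PP(0,1)$ refers to the open interval.

If $F_0$ is a fixed object, the line bundle $\lambda(V,F_0)$ on $\MM^\cl$ depends only on the class $y$ of $F_0$. Indeed, $\det V$ is an exterior product on $\MM^\cl\times S$ because $H^1(\OO_S)=0$, so $\lambda(V,\OO_p)$ does not depend on the point $p$. We write $\lambda(V,y)$, and similarly in the other argument. If $y\perp v$, the stabilizers of polystable objects act trivially on $\lambda(V,y)$, so it descends to $M$ \cite[Theorem 10.3]{Al}. We define
$$
L=\lambda(V,w)\text{ on }M,\qquad L'=\lambda(v,W)\text{ on }N.
$$

The following facts are known. They apply equally to $w$.

\begin{proposition}\label{propknown}
Let $v$ be as in Theorem~\ref{main}, and let $\sigma$ be any stability condition in $\Stab^\dagger(S)$ that is generic for $v$.
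\begin{enumerate}
\item[(a)] The stack $\MM^\cl$ is reduced, irreducible and a local complete intersection. Its dimension is $v^2+1$ for a K3 surface and $v^2$ for an Enriques surface.
\item[(b)] $M$ is a normal projective variety, and its strictly semistable locus has codimension at least $2$. For some $y\perp v$ the bundle $\lambda(V,y)$ is ample.
\item[(c)] For a K3 surface, $M$ has symplectic singularities. For $y\perp v$, the top self-intersection of $\lambda(V,y)$ is a positive constant times $(y^2)^{\dim M/2}$.
\end{enumerate}
\end{proposition}

For K3 surfaces, (b) and (c) are in \cite{BM1,BM2,PR,Sa}. Part (a) follows from the local description of $\MM^\cl$ by the moment map of a quiver \cite{AS}, together with \cite[Theorem 1.2]{CB}. For Enriques surfaces see \cite{Nu,Y1,Y2} and \cite[\S3]{NY}.

\begin{lemma}\label{lembox}
On $\MM^\cl\times\NN^\cl$ we have $\lambda(V,W)\cong L\boxtimes L'$. On $\MM^\cl\times\MM^\cl$ the bundle $\lambda(V_1,V_2)$ is also an exterior product.
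\end{lemma}

\begin{proof}
In either case, call the two families $E,F$ and fix members $E_0,F_0$. The stabilizers of closed points act trivially on
$$
\lambda(E,F)\otimes\lambda(E,F_0)^{-1}\otimes\lambda(E_0,F)^{-1}.
$$
So this bundle descends to the product of the two projective varieties. It is trivial on every fiber of both projections, hence trivial by the seesaw theorem.
\end{proof}

By (\ref{eqamp}) and Lemma~\ref{lembox} we can write
\begin{equation}\label{eqtheta}
\theta(V,W)=\sum_i s_i\otimes t_i\in H^0(M,L)\otimes H^0(N,L'),
\end{equation}
where the $t_i$ form a basis of $H^0(N,L')$. This defines the map (\ref{eqD}). Its image is the span of the $s_i$.

\section{The computation of the trace}\label{sectrace}

Let $T$ be a smooth projective variety. Let $q:Q\to T$ be a quasi-smooth morphism of relative virtual dimension $0$, where $Q$ is a closed derived subscheme of some ${\mathbb P}^m\times T$. Grothendieck's formula for derived regular embeddings \cite[Chapter 9, \S7]{GR} gives
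\begin{equation}\label{eqomega}
\omega_{Q/T}:=q^!\OO_T\cong\det{\mathbb L}_{Q/T}.
\end{equation}
For $T_0\subset T$ open we have the $\OO(T_0)$-linear trace
$$
\Tr:H^0(q^{-1}(T_0),\omega_{Q/T})\to\OO(T_0).
$$
For finite morphisms the next lemma is the classical transformation law for residues (compare \cite{SS}). We need it for fibers of any dimension.

\begin{lemma}\label{lemtrace}
Let $C$ be a perfect complex on $Q$ of rank $0$ and amplitude $[0,1]$, and let $\theta$ be the canonical section of $\det C^{-1}$. Suppose that $C$ has a section $f$ whose derived zero locus is a section $e:T\to Q$ of $q$. Put $P=\omega_{Q/T}\otimes\det C$. Then there is a nowhere vanishing section $c$ of $e^*P^{-1}$ such that
$$
\Tr(u\theta)=c\cdot e^*u
$$
for every open $T_0\subset T$ and every $u\in H^0(q^{-1}(T_0),P)$.
\end{lemma}

\begin{proof}
Since $Q$ is projective, we can write $C=[C^0\to C^1]$ with vector bundles of the same rank $n$. We first treat the universal case. Let $R$ be the coordinate ring of the space of pairs $(A,x)$, where $A$ is an $n\times n$ matrix and $x$ is a vector. Put
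$$
Y=\{Ax=0\},\qquad Y_0=\{x=0\}\subset Y.
$$
Both are complete intersections of codimension $n$. The exterior powers of $A$ give a map between their Koszul resolutions, which is $\det A$ in the top degree. Applying $\RHom_R(-,R)[n]$, we see that the trace $\omega_{Y_0}\to\omega_Y$ is the map $\OO_{Y_0}\to\OO_Y$ given by multiplication with $\det A$.

Let $\iota:\YY_0\to\YY$ be the quotient of $Y_0\subset Y$ by $\GL_n\times\GL_n$. On $\YY$ we have shown that $\theta$ factors as
$$
\OO_\YY\to\iota_*\OO_{\YY_0}\to\det C^{-1},
$$
where the second map is adjoint to an isomorphism $\OO_{\YY_0}\cong\iota^!\det C^{-1}$.

The pair $(C,f)$ defines a morphism $g:Q\to\YY$, and $T=Q\times_\YY\YY_0$ by hypothesis. So $e^*{\mathbb L}_g$ is the cotangent complex of the morphism $T\to\YY_0$ between smooth stacks. Hence $g$ is quasi-smooth near $e(T)$. It has finite Tor dimension there, so $g^*$ commutes with $R{\mathcal H}om(\iota_*\OO_{\YY_0},-)$ on line bundles. Therefore $\theta$ factors on $Q$ as
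$$
\OO_Q\to e_*\OO_T\to\det C^{-1},
$$
and the second map is adjoint to an isomorphism
$$
c:\OO_T\to e^!\det C^{-1}=e^!\omega_{Q/T}\otimes e^*P^{-1}=e^*P^{-1}.
$$
Thus $u\theta$ is the image of $c\cdot e^*u$ under the trace $e_*\OO_T\to\omega_{Q/T}$ of $e$. The traces of $e$ and $q$ compose to the trace of $qe$, which is the identity.
\end{proof}

We now construct the family to which we apply this lemma. We use that $L'$ is nef and not numerically trivial, which is proved in Proposition~\ref{proppos}.

\begin{lemma}\label{lemfamily}
There are a smooth connected projective curve $T$ and an exact triangle $V'\to X\to W'$ on $T\times S$ with the following properties.
\begin{enumerate}
\item[(a)] $V'$ and $W'$ are families of stable objects in $\MM$ and $\NN$.
\item[(b)] The map $H^0(M,L)\to H^0(T,L_T)$ is injective, where $L_T$ is the pullback of $L$ by $V'$.
\item[(c)] $X_t\in\PP(0,\frac12]$ for every $t\in T$.
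\end{enumerate}
\end{lemma}

\begin{proof}
Choose finitely many stable points of $M$ such that no nonzero section of $L$ vanishes at all of them. By Proposition~\ref{propknown}(b) they lie on an irreducible projective curve in the stable locus. Let $\Gamma$ be its normalization. Let $\Gamma'$ be a general complete intersection curve in $N$. It is smooth, it lies in the stable locus, and $L'$ has positive degree on it. By Tsen's theorem both curves carry universal families, say $V'$ and $W'$.

Fix $p\in\Gamma$. The complex $\RHom(V'_p,W'\otimes K)$ on $\Gamma'$ has rank $0$ and amplitude $[0,1]$. Its determinant has nonzero degree, so it fails to be acyclic at some $p'\in\Gamma'$. By Serre duality $\Ext^1(W'_{p'},V'_p)\neq0$.

The complex $\RHom(W',V')$ on $\Gamma\times\Gamma'$ has amplitude $[1,2]$. So the lines in the spaces $\Ext^1(W'_{p'},V'_p)$ form a projective scheme, and we have seen that it maps onto $\Gamma$. Let $T$ be the normalization of an irreducible curve in it that dominates $\Gamma$. After twisting $W'$ by a line bundle from $T$, we get a triangle that splits at no point of $T$. It satisfies (a) and (b).

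Clearly $X_t\in\PP[0,\frac12]$. If (c) fails, there is a nonzero map from $X_t$ to a stable object of phase $0$. It cannot factor through $W'_t$. So it is nonzero on $V'_t$, hence an isomorphism on $V'_t$, and the triangle splits. This is a contradiction.
\end{proof}

Let $\UU$ be the derived stack of objects $W\in\PP(0,1)$ of class $w$ such that
\begin{equation}\label{eqU}
\re Z(U)\geq-1\quad\text{for every subobject $U$ of $W$ in }\PP(0,1].
\end{equation}
This is a bound on the Harder-Narasimhan polygon. It is an open condition, because subobjects specialize \cite[\S11]{BLMNPS}. The stack $\NN$ is open in $\UU$.

Let ${\mathcal H}$ be the total space of $\RHom(V,X)$ over $\MM\times T$. It is the derived stack of triples $(t,V,j)$ with $j:V\to X_t$. Let $W$ be the cone of $j$, and let $Q\subset{\mathcal H}$ be the open substack where $W\in\PP(0,1)$. The given map $V'\to X$ defines a section $e:T\to Q$.

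\begin{proposition}\label{propQ}\
\begin{enumerate}
\item[(a)] $Q$ is a projective derived scheme. It is quasi-smooth over $T$ of relative virtual dimension $0$, and $\omega_{Q/T}\cong\lambda(V,W)$.
\item[(b)] The family $W$ defines a morphism $Q\to\UU$.
\item[(c)] The composite $V'\to X\to W$ is a section of $\RHom(V',W)$ whose derived zero locus is $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $E\in\PP(0)$ we have $\Hom(E[1],X_t)=0$. Therefore
$$
\Hom(E[1],W)=\{g\in\Hom(E,V)\mid jg=0\}.
$$
For the same reason, $jg=0$ implies that $j$ vanishes on the image of $g$ in the abelian category $\PP(0)$. Since $W\in\PP(0,1]$, a point lies in $Q$ if and only if $j$ is nonzero on every nonzero subobject of $V$ in $\PP(0)$. Taking $E=V$, we also see that points of $Q$ have trivial automorphism groups.

The stack ${\mathcal H}^\cl$ is affine over $\MM^\cl\times T$. Its good moduli space is $M\times T$, because the scalar automorphisms of $V$ rescale $j$. By \cite{AHR}, it is \'etale locally over $M\times T$ the quotient of an affine scheme by a reductive group. We apply the Hilbert-Mumford criterion to the line bundle $\lambda(v,V)$.

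A one-parameter degeneration of $(t,V,j)$ is a decreasing ${\mathbb Z}$-filtration of $V$ in $\PP(0)$ such that $j$ vanishes on $V^{\geq1}$. The weight of $\lambda(v,V)$ at the limit is
$$
\sum_k k\,\langle v,\operatorname{gr}^kV\rangle.
$$
Since $\sigma$ is generic, $\langle v,\operatorname{gr}^kV\rangle>0$ whenever $\operatorname{gr}^kV\neq0$. At a point of $Q$ we must have $V^{\geq1}=0$, so every nontrivial degeneration has negative weight. At any other point, a nonzero subobject killed by $j$ gives a degeneration of positive weight. Hence, for one choice of sign of the linearization, $Q^\cl$ is both the stable and the semistable locus. So $Q^\cl$ is projective over $M\times T$, with $\lambda(v,V)^{\pm1}$ relatively ample.

By Proposition~\ref{propknown}(b), some determinant bundle twisted by a line bundle from $T$ is ample on $Q^\cl$. It is defined on $Q$. By Serre vanishing the sections of its high powers lift to $Q$, and they embed $Q$ in a projective space.

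The relative tangent complex of $Q\to T$ is the cone of $j:\RHom(V,V)\to\RHom(V,X)$, which is $\RHom(V,W)$. The remaining claims follow from (\ref{eqamp}) and (\ref{eqomega}).

(b) In $\PP(0,1]$ we have an exact sequence $0\to X_t\to W\to V[1]\to0$. Let $U\subset W$. Then $\re Z(U\cap X_t)\geq0$ by Lemma~\ref{lemfamily}(c). The image of $U$ in $V[1]$ has central charge in $[-1,0]$. This proves (\ref{eqU}).

(c) A null-homotopy of $V'\to W$ is the same as a factorization of $V'\to X$ through $j$. The resulting map $V'\to V$ is nonzero at every point. It is therefore an isomorphism, since $V'$ is stable and the classes agree. So the derived zero locus parametrizes pairs $(V,j)$ together with an isomorphism to $(V',V'\to X)$. This is $T$.
\end{proof}

We apply Lemma~\ref{lemtrace} to $C=\RHom(V',W)$. By additivity,
$$
P=\lambda(V,W)\otimes\lambda(V',W)^{-1}\cong\lambda(V-V',X-V).
$$
The right side is defined on $\MM\times T$, and we call it $P$ there as well. It equals $\lambda(V-V',W')\otimes\lambda(V-V',V-V')^{-1}$. So Lemma~\ref{lembox} gives
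\begin{equation}\label{eqP}
P|_{\MM^\cl\times T}\cong L\boxtimes L_T^{-1}.
\end{equation}
In particular $e^*P\cong\OO_T$. Since $T$ is projective, we obtain
\begin{equation}\label{eqinterp}
\Tr\big(u\cdot\theta(V',W)\big)=c\cdot e^*u\quad\text{with a constant }c\in{\mathbb C}^*.
\end{equation}

\section{The computation of the spaces of sections}\label{secsections}

To use (\ref{eqinterp}), we have to compare sections on the derived stacks $\MM$ and $\UU$ with sections on the varieties $M$ and $N$. We begin with the inequality that controls the unstable part of $\UU$.

\begin{lemma}\label{lemnum}
Suppose that $\epsilon$ is small. If $\delta\in\Lambda$ satisfies $0\leq\re Z(\delta)\leq1$ and $0<\im Z(\delta)<1$, then $\langle\delta,v+w-\delta\rangle>0$.
\end{lemma}

\begin{proof}
Write $\delta=xv+yw+\kappa$ with $\kappa\perp v,w$. Then $Z(\delta)=x+iy+Z(\kappa)$ and
$$
\langle\delta,v+w-\delta\rangle=x(1-x)v^2+y(1-y)w^2+|\kappa|^2.
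$$
If $\kappa=0$, this is positive. Otherwise $x$ and $y$ lie in $[-\epsilon|\kappa|,1+\epsilon|\kappa|]$, and the expression is at least
$$
|\kappa|^2-\epsilon|\kappa|(1+\epsilon|\kappa|)(v^2+w^2).
$$
The vectors $\kappa$ lie in a definite lattice, so the nonzero values of $|\kappa|$ are bounded away from $0$. Hence one small $\epsilon$ makes this positive for all $\delta$.
\end{proof}

We use Halpern-Leistner's derived version of Teleman's quantization theorem \cite{Te}. Weights along a $\Theta$-stratum are normalized so that its conormal complex has positive weights.

\begin{proposition}[\cite{HL2}; see also {\cite[\S2]{HL3}}]\label{propHL}
Let ${\mathcal X}$ be a derived algebraic stack of finite type with affine diagonal, and let $i:{\mathcal S}\to{\mathcal X}$ be a closed $\Theta$-stratum. If $G$ is a bounded coherent complex such that $i^!G$ has negative weights, then $R\Gamma({\mathcal X},G)\to R\Gamma({\mathcal X}\setminus{\mathcal S},G)$ is an isomorphism.
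\end{proposition}

Suppose that ${\mathcal X}$ is quasi-smooth and $G$ is a line bundle. At a graded point, the tangent complex of ${\mathcal S}$ is the part of weight $\geq0$ of the tangent complex of ${\mathcal X}$. The normal complex $\nu$ is the part of weight $<0$. So ${\mathcal S}$ is quasi-smooth too, and $i^!G=G\otimes\omega_{\mathcal S}\otimes\omega_{\mathcal X}^{-1}$ is a shifted line bundle. Its weight is that of $G\otimes\det\nu$.

\begin{lemma}\label{lemU}
For every affine open $T_0\subset T$, restriction gives an isomorphism
$$
H^0(\UU\times T_0,\lambda(V',W))\cong H^0(\NN\times T_0,\lambda(V',W)).
$$
\end{lemma}

\begin{proof}
Harder-Narasimhan filtrations define a $\Theta$-stratification of the stack of objects of $\PP(0,1)$ \cite[\S6]{HL1}, and $\UU$ is an open union of strata. By (\ref{eqU}) and the support property there are finitely many of them. We remove the unstable ones one at a time, using Proposition~\ref{propHL}.

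Consider a stratum with factors $W_1,\dots,W_n$ of decreasing phases and of classes $w_1,\dots,w_n$, where $n\geq2$. The group ${\mathbb G}_m$ acts on $W_i$ with weight $m_i$, where $m_1>\dots>m_n$. We have
$$
\nu=\bigoplus_{i<j}\RHom(W_i,W_j)[1].
$$
Put $u_k=w_1+\dots+w_k$. The weight of $\det\nu$ is
$$
-\sum_{i<j}(m_i-m_j)\langle w_i,w_j\rangle=-\sum_{k<n}(m_k-m_{k+1})\langle u_k,w-u_k\rangle.
$$
Since $\langle v,w\rangle=0$, the weight of $\lambda(V',W)$ is
$$
\sum_im_i\langle v,w_i\rangle=-\sum_{k<n}(m_k-m_{k+1})\langle v,w-u_k\rangle.
$$
The sum of the two weights is
\begin{equation}\label{eqweight}
-\sum_{k<n}(m_k-m_{k+1})\langle v+u_k,w-u_k\rangle.
\end{equation}
For $k<n$ we have $0<\im Z(u_k)<1$, because all phases lie in $(0,1)$. We have $\re Z(u_k)\leq0$ because $u_k$ destabilizes $w$, and $\re Z(u_k)\geq-1$ by (\ref{eqU}). So Lemma~\ref{lemnum} applies to $\delta=v+u_k$, and (\ref{eqweight}) is negative.
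\end{proof}

\begin{lemma}\label{lemcl}
Let $T_0\subset T$ be an affine open set. Let $G$ be a line bundle on $\MM\times T_0$ whose restriction to $\MM^\cl\times T_0$ is $L\boxtimes G_0$. Then restriction gives
$$
H^0(\MM\times T_0,G)\cong H^0(M,L)\otimes H^0(T_0,G_0).
$$
The same holds for $\NN$ and $L'$.
\end{lemma}

\begin{proof}
On an Enriques surface the dimension of $\MM^\cl$ equals the virtual dimension. So $\MM=\MM^\cl$, and there is nothing to prove.

Let $S$ be a K3 surface. By Proposition~\ref{propknown}(a), $\MM$ is smooth-locally the derived zero locus of functions $(f_1,\dots,f_k,0)$ on a smooth scheme, where $f_1,\dots,f_k$ is a regular sequence with reduced zero scheme. Hence $\pi_n\OO_\MM=0$ for $n>1$, and $\pi_1\OO_\MM$ is a line bundle on $\MM^\cl$. The $df_i$ are generically independent, so this line bundle equals
$$
{\mathcal H}^{-1}({\mathbb L}_\MM|_{\MM^\cl})={\mathcal H}^0(\RHom(V,V)).
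$$
The identity of $V$ is a section that vanishes at no point. So $\pi_1\OO_\MM$ is trivial, and we have an exact triangle
$$
(L\boxtimes G_0)[1]\to G\to L\boxtimes G_0.
$$
The cohomology of $L$ on $\MM^\cl$ is its cohomology on $M$. It vanishes in degrees $1$ and $2$ by Proposition~\ref{proppos}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T_0\subset T$ be an affine open set on which $L_T$ has a generator $g$. Let $s\in H^0(M,L)$ and $t\in H^0(N,L')$. By (\ref{eqP}) and Lemma~\ref{lemcl}, the section $s\otimes g^{-1}$ extends uniquely to a section $\tilde s$ of $P$ on $\MM\times T_0$. By Lemmas~\ref{lemU} and~\ref{lemcl}, the section $t\otimes g$ extends uniquely to a section $\tilde t$ of $\lambda(V',W)$ on $\UU\times T_0$. We pull both back to $Q$ and put
$$
\tau(s,t)=\Tr(\tilde s\,\tilde t)\in\OO(T_0).
$$
This function does not depend on $g$, and it is compatible with shrinking $T_0$. So it is a regular function on the projective curve $T$, that is, a constant.

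By (\ref{eqtheta}) and the uniqueness of the extensions, we have
$$
\theta(V',W)=\sum_i\frac{s_i|_{T_0}}{g}\;\tilde t_i\quad\text{on }\UU\times T_0.
$$
Substituting this and $u=\tilde s$ into (\ref{eqinterp}) gives $\sum_i\tau(s,t_i)\,s_i|_{T_0}=c\,s|_{T_0}$. By Lemma~\ref{lemfamily}(b),
$$
s=c^{-1}\sum_i\tau(s,t_i)\,s_i\quad\text{in }H^0(M,L).
$$
So $D$ is surjective.

Now replace the pair $(V,W)$ by $(W,V\otimes K[1])$ and rotate $\sigma$ so that its central charge becomes $-iZ$. All hypotheses are preserved. By Serre duality,
$$
\RHom(W,V\otimes K[1])=\RHom(V,W)^\vee[-1].
$$
This complex is given by the transposed matrix, so it has the same determinant up to sign. Hence the transpose of $D$ is surjective as well.
\end{proof}

\section{Positivity}\label{secpos}

\begin{proposition}\label{proppos}
Suppose that $\epsilon$ is small. Then $L$ and $L'$ are nef and not numerically trivial. If $S$ is a K3 surface, they have no higher cohomology.
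\end{proposition}

\begin{proof}
By symmetry it suffices to treat $L$. Let $\Sigma$ be the set of classes $a=xv+yw+\kappa$ in $\Lambda$ such that $a^2\geq-2$ and $|Z(a)|\leq1$ for some $Z$ satisfying (\ref{eqadapt}). These classes satisfy
$$
|\kappa|^2\leq2+(v^2+w^2)(1+\epsilon|\kappa|)^2,
$$
so $\Sigma$ is finite for small $\epsilon$. After decreasing $\epsilon$, the equation $\im Z(a)=0$ with $a\in\Sigma$ forces $y=0$. Moving $\sigma$ inside its chamber, we may assume that $\re Z(a)$ and $\im Z(a)$ are nonzero for all $a\in\Sigma$ with $\kappa\neq0$.

For $0\leq t\leq1$ define
$$
Z_t(xv+yw+\kappa)=x+iy+\re Z(\kappa)+it\im Z(\kappa).
$$
These central charges satisfy (\ref{eqadapt}), and none of them kills a class of square $-1$ or $-2$. So they lift to a path $\sigma_t$ with $\sigma_1=\sigma$. For $t>0$, a class $a\in\Sigma$ with $\im Z_t(a)=0$ is proportional to $v$. Hence the path meets no wall for $v$ while $t>0$, and all objects of $\MM$ are $\sigma_0$-semistable.

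We have $Z_0(v)=1$ and $\im Z_0=\langle w,\cdot\rangle/w^2$. So the Bayer-Macr\`\i{} class of $\sigma_0$ on $M$ is $c_1(L)/w^2$. Their positivity lemma (\cite{BM1}, \cite[Theorem 21.25]{BLMNPS}) says that this class is nef, and that it has degree $0$ exactly on the curves of objects that are S-equivalent for $\sigma_0$.

If $S$ is a K3 surface, then $L$ is big by Proposition~\ref{propknown}(c). Since $M$ has canonical singularities and trivial canonical class, the Kawamata-Viehweg theorem gives the vanishing.

Let $S$ be an Enriques surface, and suppose that $L$ is numerically trivial. Then all objects of $\MM$ have the same $\sigma_0$-stable factors. We show that such objects form a stack of dimension at most $v^2/2$, contradicting Proposition~\ref{propknown}(a). The count follows a method of Crawley-Boevey \cite{CB2}.

Given such an object $B_0$, choose a $\sigma_0$-stable subobject $F_1$ of the same phase. Let $A_1$ be the sum of all subobjects isomorphic to $F_1$ or $F_1\otimes K$. Put $B_1=B_0/A_1$ and continue. Only finitely many sequences of polystable objects $A_1,A_2,\dots$ occur. Let $a_k,b_k$ be the classes of $A_k,B_k$. For fixed $B_k$, the extensions of $B_k$ by $A_k$, up to automorphisms of $A_k$, contribute
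$$
\langle a_k,b_k\rangle+h_k-n_k
$$
to the dimension, where $h_k=\dim\Hom(A_k\otimes K,B_k)$ and $n_k=\dim\End(A_k)$. The total is
$$
\frac{v^2}2+\sum_k\Big(h_k-n_k-\frac{a_k^2}2\Big).
$$

If $a_k^2<0$, then $F_k$ is exceptional or spherical, and there are no extensions among $F_k$ and $F_k\otimes K$. Then $h_k=0$ and $-a_k^2\leq2n_k$.

If $a_k^2\geq0$, let $l>k$ be the next index with $F_l\cong F_k$ or $F_l\cong F_k\otimes K$. Then $h_k\leq\dim\Hom(A_k\otimes K,A_l)\leq(n_k+n_l)/2$. If there is no such index, then $h_k=0$. Adding up, we find that the sum over $k$ is at most $0$.
\end{proof}

\section{A version for Gieseker moduli spaces}\label{secsheaves}

Let $\alpha,\beta$ be classes of ranks $r,s>0$ with $\chi(\alpha\otimes\beta)=0$ and $\alpha^2,\beta^2>0$. On an Enriques surface we assume that they are primitive. Suppose that $c_1(\alpha\otimes\beta)$ is ample. Let $\omega$ be its positive real multiple determined by
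\begin{equation}\label{eqom}
\frac1{\omega^2}=\frac{r^2}{\alpha^2}+\frac{s^2}{\beta^2}.
\end{equation}

\begin{theorem}\label{sheaves}
Assume that $\omega^2\geq9$ and that $\omega\cdot C\geq2$ for every curve $C\subset S$. Let $H$ be a polarization that is generic for $\alpha$ and $\beta$, and whose ray is sufficiently close to that of $\omega$. Then the strange duality map for the Gieseker moduli spaces $M_H(\alpha)$ and $M_H(\beta)$ is an isomorphism.
\end{theorem}

The class $\omega$ does not change when $\alpha,\beta$ are replaced by positive multiples. On a K3 surface of Picard rank one, all the hypotheses of the theorem reduce to $r^2/\alpha^2+s^2/\beta^2\leq1/9$.

We deduce Theorem~\ref{sheaves} from Theorem~\ref{main}. Put $v=\alpha^\vee$ and $w=\beta$. Define $x,y>0$ by
$$
w^2=s^2\omega^2(1+x^2),\qquad v^2=r^2\omega^2(1+y^2).
$$
Then (\ref{eqom}) says that $xy=1$. The vector $w/s-v/r$ has rank $0$ and square $(x+y)^2\omega^2$, so its first Chern class is $(x+y)\omega$. With $B=c_1(w)/s-x\omega$, the Mukai vectors satisfy
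\begin{equation}\label{eqtwist}
we^{-B}=s\big(1,x\omega,-\tfrac12\omega^2\big),\qquad ve^{-B}=r\big(1,-y\omega,-\tfrac12\omega^2\big).
\end{equation}
Let $\sigma_{B,\omega}$ be the geometric stability condition with central charge $\langle e^{B+i\omega},\cdot\rangle$. This central charge vanishes on $v^\perp\cap w^\perp$. It sends $v$ to $r\omega^2(1-iy)$ and $w$ to $s\omega^2(1+ix)$. So every generic $\sigma$ close to $\sigma_{B,\omega}$ is adapted to $(v,w)$.

In the next two lemmas, $\omega$ is any ample real class with $\omega^2\geq9$ and $\omega\cdot C>3/2$ for all curves $C$. We assume only the first equation of (\ref{eqtwist}), and we put $\tau=\sigma_{B,t\omega}$ with $t\geq1$.

\begin{lemma}\label{lemfour}
Let $a\in\Lambda$ be isotropic or the class of a $\tau$-stable object. If $Z_\tau(a)$ is a positive multiple of $Z_\tau(w)$, then $\langle a,w\rangle\geq4$.
\end{lemma}

\begin{proof}
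It suffices to show that $\langle a,w\rangle>3$. Write $ae^{-B}=(k,c,z)$ and $Z_\tau(a)=\frac msZ_\tau(w)$. The second equation means that
$$
c\cdot\omega=mx\omega^2,\qquad -2z=\omega^2\big(m-t^2(k-m)\big).
$$
Therefore
\begin{equation}\label{eqaw}
\langle a,w\rangle=s\omega^2\big(m(1+x^2)-\tfrac12(t^2-1)(k-m)\big).
\end{equation}
The Hodge index theorem and $a^2\geq-2$ give
\begin{equation}\label{eqhodge}
kt^2(k-m)\leq m^2x^2+km+2/\omega^2.
\end{equation}

If $k>m$, then $k\geq1$, and (\ref{eqhodge}) gives $t^2(k-m)\leq mx^2+m+2/\omega^2$. Substituting in (\ref{eqaw}), we get $\langle a,w\rangle\geq k\omega^2/2-1>3$.

If $k\leq m$, then (\ref{eqaw}) is at least $m\omega^2$ and at least $2c\cdot\omega$. This settles $k\geq1$. For $k\leq-1$, (\ref{eqhodge}) gives $m^2x^2\geq7/9$, so $c\cdot\omega>7$.

For $k=0$ we have $c=c_1(a)$ and $c\cdot\omega>0$, and it suffices to see that $c$ is numerically equivalent to an effective divisor. This follows from Riemann-Roch, unless $S$ is an Enriques surface and $c^2=-2$. In that case the stable object is the pushforward of a spherical object of rank $0$ on the K3 cover, and we apply Riemann-Roch there.
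\end{proof}

\begin{lemma}\label{lemcodim}
Let $\tau'$ be a general stability condition close to $\tau$. Then the complement of $\MM_{\tau'}(w)$ in $\MM_\tau(w)$ has dimension at most $\dim\MM_{\tau'}(w)^\cl-2$.
\end{lemma}

\begin{proof}
All dimensions in this proof are those of classical stacks. An object of the complement has $\tau'$-Harder-Narasimhan factors of classes $a_1,\dots,a_n$, with $n\geq2$. They are $\tau$-semistable of the same phase as $w$. Put $e_i=\dim\MM_{\tau'}(a_i)-a_i^2$. We use the standard dimension formulas (see \cite{BM2,NY,Y1}). The stratum has dimension
$$
\sum_i\dim\MM_{\tau'}(a_i)+\sum_{i<j}\langle a_i,a_j\rangle=w^2-\sum_i\gamma_i,\qquad\gamma_i=\tfrac12\langle a_i,w-a_i\rangle-e_i.
$$
If $a_i^2<0$, then $e_i\leq-a_i^2/2$. If $a_i$ is $m$ times a primitive isotropic class, then $e_i\leq m$. If $a_i^2>0$, then $e_i=1$ on a K3 surface and $e_i=0$ on an Enriques surface.

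In the first two cases Lemma~\ref{lemfour} gives $\gamma_i\geq1$. In the third case put $b=w-a_i$. We claim that $\langle a_i,b\rangle\geq3$. If $b^2\leq0$, then $\langle a_i,b\rangle\geq\langle w,b\rangle\geq4$ by Lemma~\ref{lemfour}. If $b^2>0$, then $a_i$ and $b$ lie in the same half of the positive cone of the hyperbolic space $Z_\tau^{-1}({\mathbb R}Z_\tau(w))$. So $\langle a_i,b\rangle\geq\sqrt{a_i^2b^2}$. Now $\langle a_i,b\rangle\leq2$ would give $a_i^2+b^2\leq5$ and $w^2\leq9$, whereas $w^2>\omega^2\geq9$. This proves the claim.

So every $\gamma_i$ is at least $\frac12$ on a K3 surface and at least $1$ on an Enriques surface. The lemma follows from Proposition~\ref{propknown}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sheaves}]
Move $\omega$ along a short path of classes $\omega'$ of the same square until it is a multiple of $H$, and put $B'=c_1(w)/s-x\omega'$. The first equation of (\ref{eqtwist}) and the inequalities $\omega'\cdot C>3/2$ hold along the way. Then follow $\sigma_{B',t\omega'}$ from $t=1$ to a large value of $t$. At the end, the semistable objects of class $w$ are the $H$-Gieseker semistable sheaves (\cite[\S14]{Br}, \cite{To,NY}).

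Lemma~\ref{lemcodim} applies at every point of this compact path. So for generic $\sigma$ near $\sigma_{B,\omega}$, the stack $\MM_\sigma(w)^\cl$ and the Gieseker stack of $\beta$ agree outside closed substacks of codimension at least $2$.

The derived dual takes $\sigma_{B,\omega}$ to $\sigma_{-B,\omega}$, and $\alpha e^{B}=r(1,y\omega,-\frac12\omega^2)$. By the same argument, $V\mapsto V^\vee$ identifies $\MM_\sigma(v)^\cl$ with the Gieseker stack of $\alpha$ outside codimension $2$.

All four stacks are local complete intersections, so corresponding line bundles have the same sections. Finally $\RHom(E^\vee,F)=R\Gamma(E\otimes F)$, so the two theta sections agree. Now apply Theorem~\ref{main}.
\end{proof}

\section{Applications}\label{secapp}

The proof of Theorem~\ref{main} used no formula for $h^0(L)$, so we can use it to derive one. In this section $S$ is a K3 surface, and we put $d_a=a^2/2+1$.

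\begin{corollary}\label{corRR}
Let $v$ be any class with $v^2>0$, and let $\sigma\in\Stab^\dagger(S)$ be generic for $v$. For every $y\in v^\perp$ we have
$$
\chi\big(M_\sigma(v),\lambda(V,y)\big)=\binom{d_v+d_y}{d_v}.
$$
In particular, both spaces in Theorem~\ref{main} have dimension $\binom{d_v+d_w}{d_v}$.
\end{corollary}

\begin{proof}
We may assume that $Z=\langle x_1+iy_1,\cdot\rangle$ with $Z(v)=1$ and $x_1\perp y_1$. Moving $\sigma$ inside its chamber, we may also assume that the only classes orthogonal to $y_1$ are proportional to $v$. The vectors $x_1$ and $v/v^2$ lie in the same half of the positive cone of $y_1^\perp$. Moving $x_1$ along the segment between them, we meet no wall for $v$ and no removed hyperplane. So we may take $x_1=v/v^2$.

Let $y\in v^\perp$ be primitive, with ray close to that of $y_1$. Then the chamber of $\sigma$ contains a stability condition $\sigma'$ adapted to $(v,y)$. The space $M_{\sigma'}(y)$ is smooth and deformation equivalent to $S^{[d_y]}$, and $\lambda(v,W)$ has Beauville-Bogomolov square $v^2$ \cite{BM1}. By \cite{EGL} its Euler characteristic is $\binom{d_v+d_y}{d_y}$. Theorem~\ref{main} and Proposition~\ref{proppos} now give the formula for $y$.

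Both sides of the formula are polynomials in $y$. Since $v^\perp$ has rank at least $2$, the primitive vectors in an open cone are Zariski dense. So the formula holds for all $y$.
\end{proof}

\begin{corollary}
In Theorem~\ref{main}, on a K3 surface, a general pair $(V,W)$ satisfies $\RHom(V,W)=0$. If $k=\binom{d_v+d_w}{d_v}$ and $W_1,\dots,W_k$ are general points of $N$, then the sections $\theta(\cdot,W_1),\dots,\theta(\cdot,W_k)$ form a basis of $H^0(M,L)$. In Theorem~\ref{sheaves}, on a K3 surface, $E\otimes F$ has no cohomology for general $E\in M_H(\alpha)$ and $F\in M_H(\beta)$.
\end{corollary}

\begin{proof}
The map $D$ is an isomorphism between spaces of dimension $k>0$, so $\theta\neq0$. Evaluations at $k$ general points form a basis of $H^0(N,L')^*$, and $D$ sends them to the sections $\theta(\cdot,W_i)$.
\end{proof}

\begin{example}
Let $(S,H)$ be a polarized K3 surface of degree $2$. Put $v_0=(1,0,-1)$ and $w_0=(0,H,0)$. These classes are orthogonal, $v_0^2=w_0^2=2$, and $v_0+iw_0=e^{iH}$. For all $k,l\geq1$ and every $\sigma$ adapted to $(kv_0,lw_0)$, Theorem~\ref{main} gives the level-rank duality
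$$
H^0\big(M_\sigma(lw_0),\lambda(v_0,W)^{k}\big)^*\cong H^0\big(M_\sigma(kv_0),\lambda(V,w_0)^{l}\big).
$$
Both sides have dimension $\binom{k^2+l^2+2}{k^2+1}$. For $k=l=1$ the two varieties are smooth fourfolds, and the dimension is $6$. For $k=l=2$ they are singular tenfolds of O'Grady's type, and the dimension is $252$.
\end{example}

\end{document}
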